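# Floating phase in the two-dimensional ANNNI model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Villain and Bak predicted in 1981 that the axial next-nearest-neighbour Ising (ANNNI) model on the square lattice has a floating phase: a critical phase of positive width, whose wave number varies continuously with the couplings. Numerical studies have since reached conflicting conclusions. We prove that this phase exists at all sufficiently low temperatures, for any values of the two ferromagnetic couplings. On an interval of the frustrating coupling we construct a translation invariant Gibbs state in which all truncated correlations decay, and one of them is bounded below by a power. The transfer matrix has the finite-size asymptotics of a free boson, with wave number and stiffness tending to the Villain–Bak values at zero temperature. The proof distinguishes two regimes. At short distances, the exclusion between dilute domain walls turns a strong interaction into a small perturbation of free fermions. At long distances, an exact renormalization map controls dislocations and lock-in terms together.

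## 1. Introduction

Competing interactions can produce modulated structures whose period is not fixed by the lattice. The standard example is the ANNNI model [Ell, FSe], an Ising ferromagnet with an additional antiferromagnetic coupling between second neighbours along one axis. When this coupling is strong, the ground state is the *antiphase*, with pattern $++--$. In three dimensions the low temperature modulated phases are commensurate with the lattice, and can be studied by contour methods [DS].

In two dimensions a different behaviour is expected. Villain and Bak [VB] described the domain walls as free fermions, and argued that the antiphase melts into a *floating phase*, with algebraic correlations and a continuously varying wave number. Two mechanisms could destroy such a phase. The walls could lock to the lattice, or dislocations of the wall array could proliferate [VB, CFHLB]. Some simulations concluded that the floating phase has zero width [SN, CD]. Others support a positive width [SMS, HC], as does the recent study [KM]. To our knowledge no proof was available.

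Existing methods for critical phases do not cover this model. The Fröhlich–Spencer method [FSp] needs a Gaussian spin-wave representation. The fermionic renormalization group treats small, local perturbations of free fermions [BGPS, GMT], and has recently been extended to interactions that are only typically small [LL]. Here the walls interact strongly and their number is not conserved. Their interaction also depends on the parity of the number of walls to their left, which is not local in the fermions.

In this paper we prove that the floating phase exists. We work close to the antiphase, where its defects are dilute, and separate a regime of quadratic dispersion from one of linear dispersion. This separation, with the exclusion principle making the interaction irrelevant in the first regime, was developed at weak coupling in [BM, GMRT]. We treat the first regime at strong coupling, by a probabilistic estimate. In the second we measure perturbations in operator norm, in which Jordan–Wigner strings cost nothing.

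### 1.1. Model and results

The spins $s_{y,t}=\pm1$, $(y,t)\in\mathbb Z^2$, have Hamiltonian
$$
\mathcal H=-\sum_{y,t}\big(J_0\,s_{y,t}s_{y,t+1}+J_1\,s_{y,t}s_{y+1,t}-J_2\,s_{y,t}s_{y+2,t}\big),\qquad J_0,J_1,J_2>0 .
$$
Let $\lambda_m$ be the largest eigenvalue of the row-to-row transfer matrix at inverse temperature $\beta$, for periodic rows of $m$ spins. We call the associated measure on $(\mathbb Z/m\mathbb Z)\times\mathbb Z$ the cylinder measure. We parametrize $J_2$ by
$$
\beta(2J_2-J_1)=\gamma\,(2-a^2\mu),\qquad \tanh\gamma=e^{-2\beta J_0},\qquad \mu\in[2,3],\tag{1.1}
$$
where $a>0$ is small. In the theory of [VB], the density of domain walls is the solution $q_*$, slightly below $1/2$, of
$$
2-a^2\mu=\frac1\pi\sin\frac{\pi q_*}{1-q_*}-\frac1{1-q_*}\cos\frac{\pi q_*}{1-q_*}.\tag{1.2}
$$
It is a strictly decreasing function of $\mu$. We write $\langle\,\cdot\,;\cdot\,\rangle$ for covariances and $\tau_z$ for translations.

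**Theorem 1.** *There are $a_0,\delta>0$ with the following property. Given $J_0,J_1>0$ and $a\in(0,a_0)$, there are $\beta_0$ and $m_0\in4\mathbb N$ such that, for all $\beta\ge\beta_0$ and $\mu\in[2,3]$:*

*(i) There are numbers $f,Q$ and $v,\eta>0$ such that*
$$
-\log\lambda_m=fm+\frac{\pi v}{m}\Big(\frac{\operatorname{dist}(Qm,\mathbb Z)^2}{\eta}-\frac16\Big)+O(m^{-1-\delta})\tag{1.3}
$$
*along the infinite set of $m\in m_0\mathbb N$ with $\operatorname{dist}(Qm,\mathbb Z)\le1/4$. The wave number $Q$ is continuous in $\mu$. As $\beta\to\infty$, uniformly in $\mu$, $Q\to q_*/2$ and $\eta\to(1-q_*)^2/2$.*

*(ii) Every limit point of the cylinder measures along these $m$ is a translation invariant Gibbs state, in which*
$$
|\langle \mathcal O;\tau_z\mathcal O'\rangle|\le C(1+|z|)^{-\delta}\quad\text{for all local }\mathcal O,\mathcal O',\qquad
\langle s_{0,0}s_{1,0};s_{0,t}s_{1,t}\rangle\ge c\,t^{-3}\quad(t\ge1).\tag{1.4}
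$$
*The constants $C,c>0$ depend on the parameters, and $C$ also on the observables.*

**Remarks.**

1. By (1.4), on a whole interval of $J_2$ the correlation length is infinite and the state has no long-range order. By (i), $Q$ covers an interval, so it takes irrational values.
2. Formula (1.3) is the ground state energy of a compact free boson of central charge one, twisted by the mismatch between $Q$ and the width.
3. We do not locate the boundaries of the phase, and we do not claim uniqueness of the Gibbs state. The number $\eta$ is defined by (1.3). It should be the decay exponent of the spin correlation, but we do not prove this. The exponents in (1.4) are not optimal.

#### 1.1.1. Origin of the floating phase

The following heuristics is not used in the proof. A *kink* is a spin equal to both of its axial neighbours. Under (1.1), kinks have density of order $a$. Two non-crossing walks at distance $1/a$ touch with probability $O(a)$ during the time they need to meet. So, at the scale of their spacing, the kinks are almost free fermions, however strong their contact interaction is.

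At larger scales there are two dangers. A dislocation creates four kinks. By the exclusion principle it has scaling dimension $4$, and is irrelevant. Lock-in terms may have dimension less than $2$, but those that do oscillate in space, and average out.

### 1.2. Organization of the work

Section 2.1 introduces the fermionic representation and an exactly solvable comparison chain. Section 2.2 sets up the two regimes. Section 2.3 controls the flow and proves Theorem 1. Appendices A and B prove the main estimates of the first and second regime. Appendix C treats the solvable chains.

Several ideas are adapted from earlier work: the elimination of redundant operators [We], the contraction of large polymers [BY], Hilbert space norms for lattice renormalization maps [KR], and the control of marginal couplings by comparison with a solvable model [BGPS].

## 2. Proof of Theorem 1

We fix the following parameters, in this order: a large ratio $L$, a small radius $\epsilon$, a cell width $h\le L^{-4}$, an initial scale $r_0\ge L^4$, the mesh $a$, and $\beta$. Unless indicated, $C,c>0$ do not depend on them, and $M$ is a large absolute constant.

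We adjust $h$, within a factor two, to be an even multiple of $a$, and choose an even multiple $h'\in[1,2]$ of $a^2\gamma$. Set
$$r_j=L^jr_0,\qquad \mathbb L=h\mathbb Z\times h'\mathbb Z,\qquad \Lambda_r=[-r,r]^2 .$$

### 2.1. Fermionic representation

#### 2.1.1. Heights and charges

Encode $(-1)^i(s_{2i},s_{2i+1})=(+,+),(-,+),(-,-),(+,-)$ by the height $\theta_i=0,1,2,3\in\mathbb Z_4$. Place the heights on the bonds of $a\mathbb Z$. The *charge* $n_x\in\{0,1,2,3\}$ at a site $x$ is the increment of the height across $x$, and $N=\sum_xn_x$. Row $t$ is placed at time $\tau=a^2\gamma t$. The ring has length $\ell=am/2$, which we take in $h\mathbb N$; thus $m_0=2h/a$.

Up to a constant per spin, a kink has weight $z=e^{-\gamma(2-a^2\mu)}$, a spin opposite to both axial neighbours has weight $b=e^{-\beta(2J_2+J_1)}$, and other spins have weight $1$. The transfer matrix becomes
$$
\mathcal T=W^{1/2}e^{\gamma\sum_yX_y}W^{1/2},
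$$
where $X_y$ flips the spin $y$ and $W=\prod_xW_x$. For $n_x=0,1,3$ we have $W_x=1,z,b$. For $n_x=2$ we have $W_x=z^2$ or $b^2$, according to the parity of the height. Let $E(\ell)=-(a^2\gamma)^{-1}\log\|\mathcal T\|$.

Expanding the exponentials gives an integral over trajectories, in which each height jumps by $\pm1$ with intensity $a^{-2}d\tau$. A jump moves a unit of charge across a bond. Call it *exceptional* if it takes a charge from $0$ to $3$ or from $3$ to $0$. The other jumps conserve $N$. The weight of a trajectory is
$$
\prod_x U_x\exp\Big(-(2a^{-2}-\mu)\int n_x\,d\tau\Big).\tag{2.1}
$$
Here $U_x$ is the product over the row times of $W_x/z^{n_x}\le1$, times a factor $e^{O(\gamma)}$ for each exceptional jump at $x$. The latter comes from replacing the sum over rows by an integral. If $n_x\le1$ at all times, then $U_x=1$.

#### 2.1.2. Solvable chains

Put $\varepsilon_a(p)=a^{-2}(2-2\cos ap)$. The *free model* of density $\rho$, with $k=\pi\rho\in[1,2]$, is obtained from (2.1) by imposing $n_x\le1$ and replacing $\mu$ by $\varepsilon_a(k)$. It describes free fermions with dispersion $\varepsilon_a(p)-\varepsilon_a(k)$. We denote their Hamiltonian by $H$, and by $H_\omega$ on a ring with twist $\omega$.

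The *$q$-boson chain*, with $-1<q\le0$, has charges in $\mathbb N$, heights in $\mathbb Z_4$, and no exceptional jumps. Its site weight is $\exp(-(2Ja^{-2}-\tilde\mu)\int n_x\,d\tau)$, times $(J[n])^{1/2}$ for each change of $n_x$ between $n-1$ and $n$. Here $[n]=(1-q^n)/(1-q)\in(0,1]$.

Given $P=(\rho,A,B)$, let $N$ be the multiple of $4$ nearest to $\rho\ell$, and set
$$
d=N-\rho\ell,\qquad \mathcal E_P(\ell)=\frac{Ad^2-B}{\ell}.
$$
A ground state energy *has parameters $P$* if it equals $f\ell+\mathcal E_P(\ell)+O(\ell^{-2})$ for large $\ell$ with $|d|\le7/4$, uniformly in $a$.

**Lemma 2.** *(a) For fixed $a$ and $\ell$, $E(\ell)\to E_*(\ell)$ as $\beta\to\infty$, uniformly in $\mu$. The limit has parameters $P_*=(\rho_*,A_*,B_*)$, continuous in $\mu$, with*
$$
\pi^2\rho_*^2=\mu+O(a),\quad A_*=\pi^2\rho_*+O(a),\quad q_*=\tfrac12-\tfrac14a\rho_*,\quad 3B_*/A_*=4(1-q_*)^2 .
$$
*(b) If $|\rho-\rho_*|\le a^3$, the free model has parameters $(\rho,A_*+O(a),B_*+O(a))$.*

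*(c) If $|P-P_*|\le a^3$, some $q$-boson chain with $J=1+O(a^3)$ and $\tilde\mu=\mu+O(a)$ has parameters $P$.*

The proof is in Appendix C. From now on the free model has $|\rho-\rho_*|\le a^3$.

#### 2.1.3. Words and interactions

Give each site the Hilbert space with basis $|n\rangle$, $n\in\mathbb N$, graded by the parity of $n$. The fermion operators $c_x,c_x^*$ act on the states $n\le1$, and the free evolution projects on these states. The field $\psi(g)=a^{1/2}\sum_xg(x)c_x$ has norm $\|g\|_2$, where $\int dx$ means $a\sum_x$.

A *word* in a rectangle consists of:

- a time-ordered product of operators of norm at most $1$, located in the rectangle, each with a definite charge modulo $4$, and with total charge $0$ modulo $4$;
- a *flux* $\nu\in\mathbb Z_4$, at a point of the boundary of the rectangle.

A word may also keep some sites empty during a time interval; this is a limit of products of projections. The flux represents the insertion of $i^{\nu\theta}$ at that point. A *monomial* is a formal commutative product of words.

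We evaluate monomials on the torus of sides $\ell$ and $T\in h'\mathbb N$. The value $\langle w_1\cdots w_p\rangle$ is zero if two rectangles have overlapping interiors, or if the total flux is not zero.

Otherwise there are sixteen classes of flat $\mathbb Z_4$ connections with monodromy $i^\nu$ around each flux. Represent each class by cuts that avoid the interiors of the rectangles. A horizontal cut along an interval $I$ inserts a power of $i^{N_I}$, where $N_I$ is the charge in $I$. A vertical cut multiplies the hopping across it by a power of $i$. The value is one quarter of the sum, over the sixteen classes, of the free traces with the words inserted. At a common time, the operators of a lower rectangle act first.

This rule reproduces the sum over heights. Indeed, a trajectory of charges lifts to heights exactly when both of its winding numbers vanish modulo $4$, and it then has four lifts. Summing $\prod i^{\nu\theta}$ over the lifts gives the same result as the sum over connections. The Jordan–Wigner sign around the ring only permutes the classes, since $N$ is even.

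By a gauge transformation, all cuts can be made horizontal, except for one vertical seam. This conjugates the operators of the words by unitaries. We obtain the basic bound:

**(S)** *Each trace is that of a product of contractions and of free evolutions $e^{-\tau H_\omega}$, $\omega^4=1$.*

In particular, by Hölder's inequality, evaluation is a bounded functional on each torus.

Each monomial carries a *frame* $\Gamma$. This is a connected union of segments containing the boundaries of its rectangles; its length $|\Gamma|$ is counted with multiplicity. An *interaction* is a complex measure $V$ on framed monomials. Its *mass* is its total variation, and
$$
\|V\|_{r,\alpha}=\sup_{\mathcal B}\int_{\Gamma\cap\mathcal B\ne\emptyset}e^{\alpha|\Gamma|/r}\,d|V|,\qquad\|V\|_r=\|V\|_{r,1},
$$
where $\mathcal B$ ranges over squares of side $r$. Exponentials are taken in the algebra of measures on monomials.

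We say that $V$ *represents a model at scale $r$* if the following hold on all tori with $T\ge\ell\ge Mr$.

- The partition function is $e^{\mathrm{const}\cdot\ell T}\langle e^V\rangle$, with the same constant on all tori.
- $V$ is invariant under $\mathbb L$ and under time reflection, which reverses and transposes words. Its rectangles have height at most $8r$.
- The part of $V$ with $|\Gamma|<\ell/2$ is the projection of a planar interaction that does not depend on the torus.

Norms include a supremum over these tori.

Finally, write $F\sim F'$ *in a rectangle* if $\langle(F-F')G\rangle=0$ for every monomial $G$ outside its interior. Expand in the hopping terms across the vertical sides. This shows that $F\sim F'$ as soon as, for each flux, they have the same *boundary amplitudes*. These are the vacuum expectations in the isolated rectangle, with arbitrary fields inserted on its boundary.

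### 2.2. Setting up the multiscale analysis

#### 2.2.1. First regime

**Proposition 3.** *Fix $h$, $r_0$ and $\epsilon'>0$. If $a$ is small enough, and then $\beta$ large enough, the ANNNI model and the chains of Lemma 2(c) are represented at scale $r_0$ by interactions with $\|V_0\|_{r_0}\le\epsilon'$.*

The proof is in Appendix A.

#### 2.2.2. Second regime

Let $\bar F$ be the mean of $\tau_{(x,0)}F$ over $x\in h\mathbb Z$, $|x|\le r_0$. In an equivalence, $O(u)$ denotes a combination of words of mass at most $Cu$.

**Proposition 4.** *For $R\ge r_0$ there are combinations $O_1^R,O_2^R,O_3^R$ of words in $\Lambda_{4R}$, of mass at most $C$, with the following properties. Let $F$ be a combination of monomials in $\Lambda_r$, of mass at most $1$. Assume $r_0\le r\le R/20$, and put $\lambda=r/R$. All equivalences hold in $\Lambda_{4R}$, with terms linear in $F$ and scalars bounded by $C$.*

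*(i) $F\sim\mathrm{const}+O(\lambda^c)$.*

*(ii) If $F$ is invariant under time reflection, then*
$$
\bar F\sim\mathrm{const}+\lambda g_1O_1^R+\lambda^2(g_2O_2^R+g_3O_3^R)+(\tau_wF''-F'')+O(\lambda^3+h+r_0^{-1}).
$$
*Here $w\in\mathbb L$, $F''$ has mass at most $C$, and $\tau_wF''-F''\sim O(\lambda^2+r_0^{-1})$. Moreover $\overline{O_1^r}\sim\lambda O_1^R+O(\lambda^2+r_0^{-1})$.*

*(iii) In the free ground state on a ring with $\ell\in[MR,2MR]$ and $|d|\le7/4$, the expectations of $O_1^R,O_2^R,O_3^R$ are, up to $O(1/R)$,*
$$
Rd/\ell,\qquad \pi R^2(d^2-\tfrac13)/\ell^2,\qquad R^2d^2/(4\ell^2).
$$

*(iv) In the free ground state on the line, $\langle O_1^R;\tau_{(0,t)}O_1^R\rangle\ge c(R/t)^2-C/R$ for $t\ge10R$.*

The proof is in Appendix B. The next lemma allows these replacements to be made everywhere at once. Let $R=Lr$.

**Lemma 5.** *Let $V$ be an interaction whose rectangles have height at most $8R$. For $z$ in a discrete set, let $N_z\sim0$ in $z+\Lambda_{4R}$, with frames in that box. Put $\|N\|=\sup_{\mathcal B}\sum_{z\in\mathcal B}\int e^{|\Gamma|/r}d|N_z|$. If $\|V\|_r+\|N\|\le e^{-CL}$, then*
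$$
\langle e^V\rangle=\big\langle e^{V-\sum_zN_z+\mathcal Q}\big\rangle,\qquad\|\mathcal Q\|_{r,1/2}\le e^{CL}(\|V\|_r+\|N\|)^2,
$$
*with $\mathcal Q$ analytic in $(V,N)$.*

*Proof.* Let $V^z$ be the part of $V$ whose frames meet $z+\Lambda_{12R}$. The rectangles of $V-V^z$ avoid $z+\Lambda_{4R}$, so $\langle N_ze^{V-V^z}\rangle=0$. Hence $\langle e^{V_u}\rangle$ is constant along the solution of
$$
\frac{d}{du}V_u=\Phi(V_u):=-\sum_zN_z\,e^{-V_u^z},\qquad V_0=V.\tag{2.2}
$$
In a product of two or more factors, we join the frame of each factor to $z$ by a segment of length at most $CR$. This is done covariantly, averaging over choices if necessary.

Such a product can meet a square $\mathcal B$ in two ways. Either $z$ is within distance $CR$ of $\mathcal B$, or a factor with frame $\Gamma$ meets $\mathcal B$. In the second case $z$ lies in one of $CL^2(1+|\Gamma|/r)$ squares of side $r$. The factor $|\Gamma|/r$ is absorbed by decreasing $\alpha$. Thus, for $\frac12\le\alpha'<\alpha\le1$,
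$$
\|\Phi(V)\|_{r,\alpha'}\le \frac{e^{CL}\|N\|}{\alpha-\alpha'}\exp\big(e^{CL}\|V\|_{r,\alpha}\big).
$$
Cauchy's estimate gives a Lipschitz bound of the same form on a ball of radius $e^{-CL}$.

We use the abstract Cauchy–Kovalevskaya theorem [Ni]. It states that if $\Phi$ is bounded and Lipschitz on the unit balls of a scale of Banach spaces, with constants $K/(\alpha-\alpha')$, then the solution exists in the space of index $\alpha$ for times $u\le c(1-\alpha)/K$. After rescaling the ball, this gives the solution of (2.2) up to $u=1$, in the norm with $\alpha=1/2$. It is bounded and analytic in $(V,N)$. Its linear part is $V-u\sum N_z$, and Cauchy's estimate bounds the remainder. ∎

Let $\mathbf O_i=hh'R^{-2}\sum_{z\in\mathbb L}\tau_zO_i^R$, so that $\|\mathbf O_i\|_R\le C$.

**Proposition 6.** *If $V$ represents a model at scale $r\ge r_0$ and $\|V\|_r\le\epsilon$, the model is represented at scale $R=Lr$ by*
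$$
V'=\sum_{i=1}^3g_i(V)\,\mathbf O_i+\mathcal S(V).
$$
*The $g_i$ are linear, with $|g_1|\le CL\|V\|_r$ and $|g_2|,|g_3|\le C\|V\|_r$. The map $\mathcal S$ vanishes at $0$ and has Lipschitz constant $C/L$, from $\|\cdot\|_r$ to $\|\cdot\|_R$.*

*Proof.* Call a monomial *short* if $|\Gamma|\le R/100$. The short part of $V$ can be written as $\sum_z\tau_zF=\sum_z\tau_z\bar F$, with $F=\sum_{p\ge1}F_p$. Here $F_p$ is reflection invariant, lies in $\Lambda_{pr}$ with $p\le L/20$, and has mass at most $Chh'r^{-2}e^{-p}\|V\|_r$.

Let $\tilde F$ be the sum of the right sides of Proposition 4(ii) for the $F_p$. The new words have frames of length at most $CR$. Apply Lemma 5 with $N_z=\tau_z(\bar F-\tilde F)$, for which $\|N\|\le e^{CL}\|V\|_r$.

The terms $\tau_wF''-F''$ cancel in the sum over $z$, and the constants are extracted. Passing to squares of side $R$ costs a factor $L^2$. This gives the bounds on the $g_i$. The other contributions to $V'$ have the following Lipschitz constants:

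- the remainders of the short monomials, $CL^2\sum_pe^{-p}(p^3L^{-3}+h+r_0^{-1})\le C/L$;
- the long monomials, $CL^2e^{-L/200}$, because of the change in the exponential weight;
- the term $\mathcal Q$, $e^{CL}\epsilon$.

The construction preserves the symmetries. Frame lengths add in products, so a term with $|\Gamma|<\ell/2$ is built only from such terms, and is the same as in the plane. ∎

### 2.3. Output of the multiscale analysis

Write $E_V=-T^{-1}\log\langle e^V\rangle$ and $\langle F\rangle_V=\langle Fe^V\rangle/\langle e^V\rangle$. A *source at $z$* is an interaction $F$ all of whose frames contain $z$. For a source, $\|F\|_r=\int e^{|\Gamma|/r}d|F|$.

**Lemma 7.** *Let $\ell\in[Mr,M'r]$ and $|d|\le7/4$. For $T$ large, $E_V$ is analytic in a ball $\|V\|_r\le c(M')$. In this ball $|E_V-E_0|\le C(M')/r$, and $|\langle F\rangle_V|\le C(M')\|F\|_r$ for every source $F$.*

*Proof.* Expand $e^V$ and divide time into segments of length about $Kr$. On a segment met by no frame, the state lies in the sector $N\in4\mathbb Z$ of $\bigoplus_\omega H_\omega$. This sector has a unique ground state and a gap at least $c/\ell$. Subtract its energy, and write the evolution as the ground state projection plus a remainder. The remainder has trace norm at most $Ce^{-cK/M'}$.

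The expansion factorizes at each projection. We obtain a hard-core gas of runs of consecutive segments. By (S), a segment met by a frame costs at most $e^{CK/M}$, since no state lies more than $C/\ell$ below the ground state of the sector. A frame meeting $p$ segments has length at least $(p-2)Kr$.

Choose $K$ large and then $\|V\|_r$ small. A run of $p$ segments then has weight at most $\xi^p$, with $\xi$ as small as we wish. A run covering the whole time circle is bounded in the same way, using Hölder's inequality. The cluster expansion [KP] converges for such a gas, and gives all the assertions. ∎

For a function $e$ of the width, define
$$
[e]_j^D=\inf_f\ \sup\big\{r_j|e(\ell)-f\ell|:\ \ell\in[Mr_j,2Mr_j],\ |d|\le D\big\}.
$$
The functions $d/r_j$, $d^2/\ell$ and $1/\ell$ are uniformly linearly independent in $[\cdot]_j^1$. Indeed, consecutive widths change $d$ by only $\rho h$.

**Proposition 8.** *Let two models, with ground state energies $E$ and $\tilde E$, be represented at scale $r_j$ by $V_j$ and $\tilde V_j$, of norm at most $\epsilon$. Put $\Delta_j=\|V_j-\tilde V_j\|_{r_j}$. Then*
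$$
\Delta_{j+1}\le CL^{-1}\Delta_j+C[E-\tilde E]_{j+1}^1.\tag{2.3}
$$
*Moreover, there are real numbers $c_i$ with $|c_i|\le C\Delta_j$ such that*
$$
\Big[E-\tilde E-\frac{c_1d}{r_j}-\frac{c_2d^2+c_3}{\ell}\Big]_{j+1}^{7/4}\le CL^{-1}\Delta_j .\tag{2.4}
$$

*Proof.* By Proposition 6, $V_{j+1}-\tilde V_{j+1}=\sum g_i\mathbf O_i$ up to an error of norm $C\Delta_j/L$. Here $|g_1|\le CL\Delta_j$ and $|g_2|,|g_3|\le C\Delta_j$.

Apply Lemma 7 with $M'=2M$ and expand to first order. The nonlinear terms contribute at most $CL^2\epsilon\Delta_j/r_{j+1}$. As $T\to\infty$, the linear terms are given by Proposition 4(iii). Thus, up to a multiple of $\ell$,
$$
E-\tilde E=-\frac{g_1d}{r_{j+1}}-\frac{\pi g_2(d^2-\frac13)+\frac14g_3d^2}{\ell}+O\Big(\frac{\Delta_j}{Lr_{j+1}}\Big).
$$
Taking real parts gives (2.4). Linear independence gives $\sum|g_i|\le C[E-\tilde E]^1_{j+1}+C\Delta_j/L$, which proves (2.3). ∎

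#### 2.3.1. Proof of Theorem 1(i)

Set $|P-P'|_j=r_j|\rho-\rho'|+|A-A'|+|B-B'|$ and $\delta_j=K_02^{-j}/r_0$. We construct parameters $P_j$ such that
$$
[E-\mathcal E_{P_j}]_j^{3/2}\le\delta_j,\qquad|P_j-P_{j-1}|_{j-1}\le K\delta_{j-1},\tag{2.5}
$$
where the seminorm refers to the density $\rho_j$. The constants $K_0$ and $K$ are absolute.

Choose $j_*$ with $4K\delta_{j_*}\le a^3$, and put $P_j=P_*$ for $j\le j_*$. By Lemma 2(a), (2.5) holds for $j\le j_*$ if $K_0$ and then $\beta$ are large.

Suppose that (2.5) holds up to an index $n\ge j_*$. Then $|P_n-P_*|\le a^3$, and $|P_j-P_n|_j\le2K\delta_j$ for $j<n$. Let $\tilde E$ be the energy of a $q$-boson chain with parameters $P_n$. Run the multiscale construction for both models from the start, with reference density $\rho_n$. By Proposition 3, we may assume that both initial norms are at most $\delta_0/2$.

We first compare each model with the free model, for which $V_j=0$. By (2.5) and Lemma 2(b), the seminorm in (2.3) is at most $C(K\delta_0+a)$ at every scale up to $n$. Induction on $j$ gives
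$$
\|V_j\|_{r_j},\ \|\tilde V_j\|_{r_j}\le C(K\delta_0+a)\le\epsilon\qquad(j\le n).\tag{2.6}
$$
The last inequality holds for $r_0$ large and $a$ small. So the construction is defined up to scale $r_{n+1}$.

Next we compare the two models with each other. We have $[E-\tilde E]_j^1\le C\delta_j(1+K\mathbf 1_{j<n})$ for $j\le n$. Iterating (2.3) gives
$$
\Delta_n\le C(1+K/L)\,\delta_n\le C'\delta_n,\tag{2.7}
$$
where $C'$ does not depend on $K$ once $L\ge K$.

Up to a multiple of $\ell$, the correction in (2.4) is exactly $\mathcal E_{P_{n+1}}-\mathcal E_{P_n}$ for some $P_{n+1}$ with $|P_{n+1}-P_n|_n\le CC'\delta_n$. We take $K=CC'$. The remaining error is at most $CC'\delta_n/L+C/r_{n+1}\le\delta_{n+1}$. Replacing $\rho_n$ by $\rho_{n+1}$ changes $d$ by at most $2MLK\delta_n\le1/4$ at this scale. This proves (2.5) for $n+1$.

Hence $P_j$ converges to some $P=(\rho,A,B)$. From now on the reference density is this $\rho$, and the comparison chain has parameters $P$. The same argument gives (2.6), and $\Delta_j\le CK\delta_j$, for all $j$.

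Apply Lemma 7 with $M'=2ML$. For $\ell\in[Mr_j,2Mr_{j+1}]$ and $|d|\le1$ we obtain
$$
|E(\ell)-f_j\ell-\mathcal E_P(\ell)|\le C(L)\,\delta_j/r_j .
$$
Consecutive ranges overlap, so $|f_j-f_{j+1}|\le C(L)\delta_j/r_j^2$, and $f_j$ can be replaced by its limit. This is (1.3), with
$$
Q=\tfrac14-\tfrac18a\rho,\qquad\eta=\frac{3B}{8A},\qquad v=\frac{12a\gamma B}{\pi}.
$$
As $\beta\to\infty$ we can let $j_*\to\infty$. Then $P\to P_*$, which gives the stated limits.

It remains to prove continuity. Fix $n$, and let $P_j'$ be the sequence for a nearby value $\mu'$. Each $E(\ell)$ is continuous in $\mu$. We claim that $|P_j-P_j'|_j\le C\delta_j$ for $j\le n$, if $\mu'$ is close enough to $\mu$.

This holds for $j=0$. If it holds for $j-1$, then $|P_j-P'_j|_j\le CL\delta_{j-1}$ is small, so both bounds (2.5) apply on the widths with $|d|\le1$. Linear independence then gives the claim for $j$. Since $|P-P_n|\le2K\delta_n$, and likewise for $\mu'$, the limit $P$ is continuous. ∎

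#### 2.3.2. Proof of Theorem 1(ii)

All estimates are first made on a torus. We let $T\to\infty$, and then $\ell\to\infty$ with $|d|\le1$.

*Upper bound.* It suffices to consider two products of spins, located near $z_1$ and $z_2$. By Appendix A.4, their covariance is
$$
\partial_{\alpha_1}\partial_{\alpha_2}\log\big\langle\exp(V_0+\alpha_1F^1+\alpha_2F^2+\alpha_1\alpha_2G)\big\rangle\Big|_{\alpha=0}.\tag{2.8}
$$
Here $F^i$ is a source at $z_i$, and the frames of $G$ contain both points. Their norms are bounded uniformly in $z_1,z_2$.

At each step we apply Lemma 5 to the whole exponent. We include the null terms that replace the short monomials of the sources by Proposition 4(i), and we extract the constants. Since the sources are anchored, there is no factor $L^2$. Analyticity of $\mathcal Q$ gives
$$
\|F^i_{j+1}\|\le\tfrac14\|F_j^i\|,\qquad\|G_{j+1}\|\le\tfrac14\|G_j\|+e^{CL}\|F_j^1\|\,\|F_j^2\|,
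$$
each norm being taken at its own scale. So $\|G_j\|\le\mathrm{const}\cdot3^{-j}$.

The covariance is the sum of the constants extracted from the $G_j$, plus a term from the last scale. The latter tends to zero with $1/\ell$, by Lemma 7. As long as $r_{j+1}<|z_1-z_2|$, $G_j$ has no short monomials and yields no constant. This proves the first bound in (1.4).

Comparing the flows of one source under $V_j$ and under $0$ gives, in the same way,
$$
|\langle F\rangle_{V_j}-\langle F\rangle_0|\le e^{CL}\epsilon\,\|F\|_{r_j}+o(1)\qquad(\ell\to\infty).\tag{2.9}
$$

*Lower bound.* Let $\mathcal O$ be the sum of $\frac12s_y(s_{y-1}+s_{y+1})$ over the spins associated with the sites $|x|\le r_0/L$, in the row at time $h'/2$. On free trajectories it equals $\sum n_x$. By Appendix A.4, its source is, up to a constant,
$$
F_0=c_0(O_1^{r_0}+F_0^\perp),\qquad c_0\ne0,\quad\|F_0^\perp\|\le C/L .
$$
It is invariant under time reflection about its centre.

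Take two copies of $\mathcal O$, separated in time by $t$, the multiple of $h'$ nearest to $K_1r_n$. Here $K_1$ is a large absolute constant. At each of the first $n$ steps, replace each observable by its horizontal average, and use Proposition 4(ii) in place of (i). This is legitimate because the construction is covariant under $\mathbb L$ and (2.8) is bilinear in the observables. Induction gives
$$
F_j=c_j(O_1^{r_j}+F_j^\perp),\qquad\|F_j^\perp\|\le C/L,\qquad c_{j+1}=c_jL^{-1}(1+O(1/L)).
$$

All frames of $G_j$, $j\le n$, have length at least $t$, so no constant is extracted from it. Lemma 5 controls a stronger exponential weight than the one used at the next scale. Therefore
$$
\|G_{j+1}\|\le e^{CL-t/(4r_j)}\big(\|G_j\|+\|F_j\|^2\big),\qquad G_0=0 .
$$
For $j<n$ we have $t/r_j\ge K_1L/2$. Choosing $K_1$ large gives $\|G_n\|\le|c_n|^2/L$.

Apply (2.9) to $F_n^1F_n^2$, to $F_n^i$ and to $G_n$, and use Proposition 4(iv). The averaged observable $\bar{\mathcal O}$ satisfies
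$$
|\langle\bar{\mathcal O};\tau_{(0,t)}\bar{\mathcal O}\rangle|\ge|c_n|^2\big(cK_1^{-2}-C(K_1)/L\big)\ge\mathrm{const}\cdot(2L)^{-2n}\ge\mathrm{const}\cdot t^{-3}.
$$

The matrix $\mathcal T$ is symmetric and positive definite. Hence, for functions of one row, the covariance at separation $t$ is a positive semidefinite form, non-increasing in $t$. The observable $\bar{\mathcal O}$ is a positive combination of horizontal translates of $s_{0,0}s_{1,0}$, with total weight independent of $n$. The Cauchy–Schwarz inequality gives the second bound in (1.4) along our geometric sequence of separations. Monotonicity extends it to all separations. ∎

## Appendix A. The first regime: proof of Proposition 3

### A.1. Polymers

Divide the torus into cells of size $h\times h'$. Write the weight of each cell as its free weight plus a difference $f$, and expand the product.

In each row of cells, take the open neighbourhood of radius $6$ of the cells carrying a factor $f$. Each connected component defines a *polymer*: an interval $X$, with a set $Y\ne\emptyset$ of such cells. We have $|X|\le13|Y|$. At each end, $X$ has a *buffer* of length $6$ in which the dynamics is free.

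The heights between the buffers are determined by the trajectory of charges and by the height at one bond at the bottom time. We choose this bond at the inner end of the left buffer. Fourier expansion in its height produces a flux.

We prove that, for every $K$, the polymer has the same boundary amplitudes as a combination of words of mass at most
$$
\varepsilon\,C^{|X|}K^{-|Y|/4},\tag{A.1}
$$
where $\varepsilon\to0$ when $\beta\to\infty$ and then $a\to0$.

This implies the proposition. Let $V_0$ be the sum of these combinations, averaged with its time reflection. Products of overlapping words evaluate to zero, so $\langle e^{V_0}\rangle$ is the partition function. There are at most $2^{p/h}$ polymers with $|X|\le p$ and a given first cell. So (A.1), with $K$ large, gives $\|V_0\|_{r_0}\le C(h,r_0)\varepsilon$.

A polymer that closes around the ring needs no buffers. Its words are allowed to depend on the twist. The estimates below are unchanged, except that a cyclic order replaces the linear order.

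### A.2. Cutting the buffers

Use coordinates in which a buffer is $[-3,3]$. Let $S'$ be its vacuum propagator with Dirichlet conditions, and $S''$ the same with the site $0$ kept empty. Let $D$ be the free heat operator. Choose a smooth $\chi(x)$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Define
$$\mathcal J\phi=\delta(\tau)\chi\phi+[D,\chi]\phi,$$
and let $\mathcal J^*$ be its time reflection. Put $\mathcal K=\mathcal J^*(S'-S'')\mathcal J$.

If $\phi$ is the $S''$-solution generated by a boundary point, then $\mathcal J\phi$ generates $\chi\phi$, which agrees with $\phi$ near $0$. Decomposing a walk at its first and last visit to $0$ therefore gives
$$
S''\mathcal KS''=S'-S''\quad\text{between boundary points.}
$$
By Wick's theorem, the buffer has the same boundary amplitudes as the buffer with $0$ kept empty and the Wick-ordered exponential of $\mathcal K$ inserted.

The kernel $S'-S''$ is given by the reflection principle. It is a sum of heat kernels, with arguments $|x|+|x'|$ and its images. On the supports of $\mathcal J$ and $\mathcal J^*$, either these arguments are at least $1$ or the time separation is $h'$. So $\mathcal K$ is smooth on each side of $0$, uniformly in $a$.

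A Fourier expansion gives $\mathcal K=\sum_\alpha\kappa_\alpha\,\eta_\alpha\otimes\zeta_\alpha$, with bounded test functions, each supported on one side of $0$, and $\sum\kappa_\alpha^{1/6}\le C$. Each index occurs at most once in a fermionic monomial, and
$$
\sum_{|I|=p}\prod_{\alpha\in I}\kappa_\alpha\le C^p/(p!)^6 .\tag{A.2}
$$
Undoing the Wick ordering costs at most $C^pp!$.

Do this in both buffers. The interval between the two empty sites now evolves independently, by an operator $\mathsf M$ containing $n\le2p$ fields. Write its singular value decomposition as $\sum_is_i|u_i\rangle\langle v_i|$. Each term is realized by a word: apply $|0\rangle\langle v_i|$ at the bottom, keep the interval empty, and apply $|u_i\rangle\langle0|$ at the top. The fields outside the interval remain in the word.

By (A.2), the bound (A.1) follows from the trace norm estimate
$$
\|\mathsf M\|_1\le C^{|X|}K^{-|Y|/4}(n!)^2\big(C^n\varepsilon_a+C_a^n\,o(1)\big).\tag{A.3}
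$$
Here $\varepsilon_a\to0$ as $a\to0$, $C_a$ may depend on $a$, and $o(1)$ refers to $\beta\to\infty$. The times of the fields are fixed.

### A.3. The trace norm

Split the time interval at its middle, and sum over the height at the reference bond there. For each cell use
$$w_1w_2-w_1^0w_2^0=(w_1-w_1^0)w_2+w_1^0(w_2-w_2^0).$$
This gives at most $4\cdot2^{|Y|}$ products of two operators. In each product, one operator contains at least half of the differences.

It therefore suffices to bound the Hilbert–Schmidt norm of such an operator $\mathsf M'$, with differences on a set $Y'$. We show that
$$
\|\mathsf M'\|_2\le C^{|X|}K^{-|Y'|/2}\big(C^n(n!)^{3/2}\varepsilon_a+C_a^n\,o(1)\big),\tag{A.4}
$$
with $\varepsilon_a$ replaced by $1$ if $Y'=\emptyset$. We bound all matrix elements by their absolute values.

**Without exceptional jumps.** Regard a charge $n_x$ as $n_x$ particles, and label the particles in increasing order. A trajectory becomes a weakly ordered family of walks, each jumping at rate $a^{-2}$ in either direction. A walk starts at the bottom or at a field, and ends at the top or at a field.

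Both the true and the free weights are bounded by the weight of independent walks, times $C$ per walk, times $e^\xi$. Here $\xi$ is $Ca$ times the total duration of the walks, plus $Ca^3$ times their number of jumps. Expand $e^\xi$ as a sum over Poisson *marks* on the walks. A cell of $Y'$ contributes only if it contains a mark or a multiply occupied site.

Call a *witness* either a marked walk, or a pair of walks that touch without crossing. Then each cell of $Y'$ is visited by all the walks of some witness.

Let the initial and final states $\mathbf x,\mathbf y$ contain $N_1$ and $N_2$ particles. Once the ranks at which the fields act are fixed, the order determines how endpoints are matched. There are at most $n!\,e^{N_1+2n+1}$ choices of ranks. The heat kernel across the time interval is at most $Ca$, and a field has coefficients at most $Ca^{1/2}$. Hence
$$
|\mathsf M'(\mathbf x,\mathbf y)|\le C^{n+1}n!\,(Ca)^{(N_1+N_2)/2}.
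$$

Use this bound for one factor in $\sum|\mathsf M'(\mathbf x,\mathbf y)|^2$. In the other factor, drop the ordering and retain only the existence of the witnesses. The walks running from bottom to top then form a Poisson process, with starting intensity $Ca$ per site and normalization $e^{C|X|}$. (Identical walks have no jumps. We merge them into a single marked walk, whose added intensity is $O(e^{-1/a^2})$.)

There are also at most $n$ independent walks attached to the fields, in at most $2^nn!$ ways. Each is run forward or backward from a point whose distribution has mass at most $Ca$ per site.

Give each walk the weight $K^{\#\text{cells visited}}$. This has all moments bounded uniformly in $a$, by the Gaussian tail of the range. Witnesses are rare, for two reasons:

- A walk is marked with probability $O(a)$.
- Given the shapes of two walks, at most two relative shifts make them touch without crossing. So one starting point is confined to two sites, of total mass $O(a)$.

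Choose a maximal family of witnesses having no walk in common. By maximality, its walks visit every cell of $Y'$. The indicator of our event is therefore at most $K^{-|Y'|}$ times the sum of the weights of all such disjoint families. If $Y'\neq\emptyset$, only nonempty families count.

The Poisson moment formula bounds the expectation of that sum by $C(K,h)\,a\,e^{|X|}C^nn!$, once $a$ is small. The factor $n!$ counts pairings among the walks attached to fields. This gives the first term in (A.4), with $\varepsilon_a=C(K,h)\sqrt a$.

**With exceptional jumps.** An exceptional jump begins or ends a time interval during which some site has charge $3$. There are two possibilities.

- The interval contains a row time. It then carries a factor at most $(b/z^3)^{1/2}$, shared by at most two exceptional jumps.
- Its other endpoint is a jump at the same site, within time $a^2\gamma$. We call that jump a *companion*.

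Call the exceptional jumps and their companions *defects*, and link each to its companion. A linked cluster of $p\ge2$ defects has total measure at most $|X|C_a^p\gamma^{p-1}$. An isolated defect carries a factor $(b/z^3)^{1/4}$. So the integral over nonempty sets of defects, with any fixed weight $C_a$ per defect, is at most $e^{o(1)|X|}-1$.

Fix $p$ defects. At each one, regard the particles on its two sites as removed and created again. At most $p'=n+12p$ walks are then attached to a defect or a field.

Their initial positions can be chosen in at most $C^{|X|}a^{-p'}$ ways. Their total jump rate is at most $2p'a^{-2}$. So the sum over their histories, with weight $K^{\#\text{cells visited}}$, is at most $C^{|X|}C_a^{p'}$.

For each such history, the other walks form a weakly ordered family running from bottom to top. It has witnesses in all the cells of $Y'$ not already visited. The previous estimate, with $n=0$, bounds its Hilbert–Schmidt norm. The triangle inequality now gives the second term in (A.4). ∎

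### A.4. Observables

To insert a product of spins, treat the cells meeting its support like those of $Y$ when forming polymers. Their weights are still expanded as the free weight plus $f$. The spins are bounded functions of the heights, so (A.1) persists, with a constant depending on the observable. The factor $\varepsilon$ is absent when $Y=\emptyset$.

Let $F^i$ be the sum over the families of polymers covering the $i$-th support. Let $G$ be the sum over the families covering both supports in which some polymer meets both. This gives (2.8).

For the observable $\mathcal O$ of Section 2.3.2, declare the whole box $\Lambda_{4r_0}$ around it to be its support. Since $|\mathcal O|\le CN$, it only changes the constant per walk in Appendix A.3. The terms containing a difference $f$ have norm at most $C(h,r_0)\varepsilon$.

The remaining term is $\sum_{|x|\le r_0/L}n_x$, in a free box. Wick-order it and apply (B.4) below, with $R=r_0$. It is equivalent to
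$$\mathrm{const}+(2/L)\big(O_1^{r_0}+O(1/L)\big),$$
because the terms oscillating like $e^{\pm2ikx}$ have relative size $O(L/r_0)$.

## Appendix B. Local replacement: proof of Proposition 4

### B.1. A Wick expansion on an annulus

Let $D=\partial_\tau+\varepsilon_a(-i\partial_x)-\varepsilon_a(k)$ and $v_0=\varepsilon_a'(k)$. Let $S$ be the ground state propagator on the line. The symbol of $D$ has two simple zeros, at frequency $0$ and momenta $\pm k$. Cutting off smoothly near them gives, for $z=(x,\tau)$ with $|z|\ge1$,
$$
S(z)=\sum_\pm e^{\pm ikx}S_\pm(z),\qquad S_\pm(z)=\frac1{2\pi(v_0\tau\mp ix)}+O(|z|^{-2}).\tag{B.1}
$$
Each derivative of $S_\pm$, or of the error, gains a factor $|z|^{-1}$, uniformly in $a$.

Let $\chi_r$ be a smooth cutoff, equal to $1$ on $\Lambda_{2r}$ and to $0$ outside $\Lambda_{3r}$. Convolution with $-[D,\chi_{r/6}]S$ reproduces solutions of $D\phi=0$ and has range $r/2$. Compose it with $[D,\chi_r]$. By (B.1), the resulting kernel is a sum of two terms of the form $r^{-3}e^{\pm ik(x-x')}$ times a smooth function of $(z/r,z'/r)$.

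A partition of unity and a Fourier series therefore give, for solutions on the annulus,
$$
[D,\chi_r]\phi=\sum_\alpha\kappa_\alpha\,\eta_\alpha\int\zeta_\alpha\phi,\qquad\sum_\alpha\kappa_\alpha(1+|\alpha|)\le C.\tag{B.2}
$$
Each test function is $r^{-3/2}e^{\pm ikx}$ times a bounded function varying on the scale $r/(1+|\alpha|)$. The associated fields have mass $\int\|\eta_\alpha(\cdot,\tau)\|_2\,d\tau\le1$, and likewise for $\zeta_\alpha$.

The construction is local, so it also applies when a cut crosses the annulus. We let $\alpha$ include the indices for the adjoint equation. For a finite set $I$ of indices, write $\kappa^I=\prod_{\alpha\in I}\kappa_\alpha$, and similarly for products of fields. Then $\sum_{|I|=p}\kappa^I\le C^p/p!$.

Suppose that $F$ has total flux $\nu$. We define a Gaussian word $\Sigma$ with the same flux, and a functional $\omega$.

If $\nu=0$, let $\Sigma=1$ and let $\omega$ be the ground state on the line.

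If $\nu\ne0$, let $\Sigma$ be the flux $\nu$ at $(-r,0)$, times $\exp(i\sum_xg(x)n_x)$ at time $0$. Here $g$ decreases smoothly from $\pi\nu/2$ to $0$ on $[-r,r]$. Take a ring of length $\ell$ close to $Mr$. On it, $\Sigma$ is the second quantization of $e^{ig}$, with $g$ extended so that $g(x+\ell)=g(x)-\pi\nu/2$.

Let $\Omega$ be a Fermi sea filling $[-k,k]$ up to $O(1/r)$. Let $\Omega'$ be obtained from it by shifting all momenta by $-\pi\nu/(2\ell)$. Define $\omega(\cdot)$ as the matrix element between $\Omega$ and $\Omega'$ of the evolution over $|\tau|\le4r$, normalized by $\omega(\Sigma)=1$.

The overlap $\langle\Omega',\Sigma\Omega\rangle$ is a Toeplitz determinant with symbol $e^{i\tilde g}$, where $\tilde g$ is a fixed smooth real periodic function. The errors from discrete Fourier coefficients are smaller than any power of $a/r$. By the strong Szegő theorem [BS], its modulus tends to $\exp(-\sum_{j\ge1}j|\tilde g_j|^2)>0$ as $r\to\infty$. Both seas have energy within $C/r$ of the minimum over all twists. So (S) shows that $\omega$ is bounded by $C$ times the mass.

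The functional $\omega(\Sigma\,\cdot)$ obeys Wick's theorem. Denote its propagator by $S_\omega$ and its Wick ordering by colons. We claim that, in $\Lambda_{4r}$,
$$
F\sim\Sigma\sum_I\pm\,\kappa^I\,\omega\big(F:\!\psi(\eta)^I\!:\big)\ :\!\psi(\zeta)^I\!:\ ,\tag{B.3}
$$
where $\psi$ stands for either type of field.

To prove this, write $F=\Sigma F'$ by moving and merging the cuts inside $\Lambda_r$. By the Trotter and Dyson expansions, it suffices to treat the case where $F'$ is a polynomial in the fields. Write it as $:\!\mathcal G(\psi)\!:$.

In a boundary amplitude, with vacuum propagator $S'$, the fields of $\mathcal G$ contract with one another through $S'-S_\omega$, and with the boundary through $S'$. Both kernels solve the homogeneous equation in the box. So a field inside a Wick product may be replaced by any linear functional that agrees with it on solutions.

On $\Lambda_r$, a solution satisfies $\phi=S_\omega[D,\chi_r]\phi$. Substitute (B.2) in $\mathcal G$. The coefficient of $\psi(\zeta)^I$ is then the one in (B.3), by Wick's theorem. This proves the claim.

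A Wick product of $|I|$ of these fields has mass at most $C^{|I|}$. The coefficient in (B.3) is at most $C^{|I|}\kappa^I$, and it vanishes unless $I$ has charge $0$ modulo $4$. So the series has mass at most $C$.

### B.2. Nonzero flux

*Averaging.* Apply (B.3), at scale $2r$, to $\tau_{(x,0)}F$. In each coefficient, move the translation to the states and to the sources. The momenta of $\Omega$ and $\Omega'$ differ by $\nu k/2+O(1/r)$. The sources carry factors $e^{\pm ikx}$, and they occur in even number.

Each coefficient is therefore a sum of terms $e^{ipx}u(x)$, with
$$
p\in\pm\nu k/2+2k\mathbb Z+O(1/r),\qquad|u|+r|u'|\le C^{|I|}\kappa^I\prod_{\alpha\in I}(1+|\alpha|).
$$
Since $\nu\in\{1,2,3\}$, we have $|p|\ge1/3$. If $|I|\le1/h$, then also $|p|\le\pi/h$, and summation by parts in the mean over $x$ gains a factor $C/r_0$. The terms with $|I|>1/h$ have total mass at most $Ch$. Hence $\bar F\sim O(h+r_0^{-1})$.

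*Decay without averaging.* Apply (B.3) at scale $r$, and then at scale $R$. We must bound matrix elements of the word $\Sigma$ of scale $r$ on a ring of length about $MR$, with $n$ further fields.

Let $\mathcal N$ and $\mathcal N'$ count particles and holes relative to $\Omega$ and $\Omega'$. The free evolution preserves these numbers, and a field changes them by one. So the matrix element is at most $C4^n\|2^{-\mathcal N'}\Sigma\,2^{-\mathcal N}\|$.

Let $\Pi,\Pi'$ be the one-particle projections on the two seas. The last norm factorizes over the principal angles $\vartheta_i$ between $\Pi'$ and $e^{ig}\Pi e^{-ig}$. A $2\times2$ computation bounds each factor by $1-c\sin^2\vartheta_i$.

On the ring, $e^{ig}$ approximates a function with one jump. Its $j$-th Fourier coefficient has modulus at least $c/|j|$ for $1\le|j|\le cR/r$. Therefore
$$
\sum_i\sin^2\vartheta_i=\|(1-\Pi')e^{ig}\Pi\|_2^2\ge c\log(R/r)-C .
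$$
The matrix element is at most $C4^n\lambda^c$. Summing the two series gives $F\sim O(\lambda^c)$.

### B.3. Zero flux

On solutions in $\Lambda_{4R}$ we have $\phi=S[D,\chi_R]\phi$ on $\Lambda_R$. Expand $S_\pm$ in (B.1) to first order in $z$. For $1\le r\le R$ and $|z|\le r$, this gives, on solutions,
$$
\psi(z)=R^{-1/2}\Big[\sum_\pm e^{\pm ikx}\Big(\Psi_\pm+\frac{x\pm iv_0\tau}{R}\Psi_\pm'\Big)+O(r^2/R^2)\Big].\tag{B.4}
$$
The fields $\Psi_\pm,\Psi_\pm'$ are supported on the annulus, do not depend on $z$, and have mass at most $C$. The error is a field of the indicated mass.

The adjoint formula has $e^{\mp ikx}$, $\Psi_\pm^*$ and $\Psi_\pm'^*$. We define these so that time reflection exchanges $\Psi_\pm$ with $\Psi_\mp^*$, and $\Psi_\pm'$ with $\Psi_\mp'^*$.

Substitute (B.4) into (B.3). Each $\psi(\zeta)$ becomes
$$
\sum_\pm\big(\lambda^{1/2}b_\pm\Psi_\pm+\lambda^{3/2}b_\pm'\Psi_\pm'\big)+O(\lambda^{5/2}),\qquad|b_\pm|,|b_\pm'|\le C .
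$$
This proves (i). Translating $F$ by $x$ changes the coefficients to
$$
e^{\pm ikx}b_\pm,\qquad e^{\pm ikx}(b_\pm'+xb_\pm/r).\tag{B.5}
$$

No generator can occur twice in a Wick product, and the charge is $0$ modulo $4$. So, up to $O(\lambda^3)$, only the following terms remain:

- the constant;
- the bilinears $:\!\Psi^*\Psi\!:$, of order $\lambda$;
- the bilinears with one primed field, of order $\lambda^2$;
- the term $O_3^R=\ :\!\Psi_+^*\Psi_+\Psi_-^*\Psi_-\!:$, of order $\lambda^2$.

In particular, terms of charge $\pm4$ are $O(\lambda^4)$. By (B.5), bilinears that mix the two signs are $O(1/r_0)$ after averaging.

Let $F_\pm$ be $:\!\Psi_\pm^*\Psi_\pm\!:$ at scale $r$. Its coefficients are $b_\pm=1+O(1/r)$ and $b_\mp=O(1/r)$, since the cross terms are oscillatory integrals. Take $w=(x,0)\in\mathbb L$ with $x$ close to $r$. By (B.5),
$$
\tau_wF_\pm-F_\pm\sim\lambda^2\,\frac xr:\!\Psi_\pm^*\Psi_\pm'+\Psi_\pm'^*\Psi_\pm\!:+\ O(\lambda^3+1/r).
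$$
So these two bilinears can be absorbed into $\tau_wF''-F''$.

Finally, average the equivalence with its time reflection. The surviving bilinears are
$$
O_1^R=\sum_\pm:\!\Psi_\pm^*\Psi_\pm\!:\,,\qquad O_2^R=-i\sum_\pm\pm:\!\Psi_\pm^*\Psi_\pm'-\Psi_\pm'^*\Psi_\pm\!:\,.
$$
Together with Appendix B.2, this proves (ii).

For (iii), the difference between the propagator of the ring and $S$ is a solution in the box. It is a sum of terms $e^{\pm ikx}$ times functions smooth on scale $R$. By (B.4), the fields $\Psi$ and $\Psi'$ read off the values and derivatives of these functions, up to $O(1/R)$.

The Euler–Maclaurin formula gives the excess density at each Fermi point as $d/(2\ell)$. It gives the first moment of the excess, in the variable $|p|-k$, as $\pi(d^2-\frac13)/(4\ell^2)$. Wick's theorem now gives (iii). In the same way, (B.1) shows that the covariance in (iv) is $2R^2(2\pi v_0t)^{-2}+O(1/R)$. ∎

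## Appendix C. Solvable chains: proof of Lemma 2

Put $I_i=i-(N+1)/2$, and define the energy of hard rods by
$$
E^\alpha(\ell,N)=\sum_{i=1}^N\varepsilon_a\Big(\frac{2\pi I_i}{\ell+\alpha aN}\Big).
$$
With $\varrho=N/\ell$ and $u=1+\alpha a\varrho$, this equals $\ell e(\varrho)-b(\varrho)/\ell+O(\ell^{-3})$ for bounded $\varrho$, where
$$
e(\varrho)=\frac2{a^2}\Big(\varrho-\frac u{\pi a}\sin\frac{\pi a\varrho}u\Big),\qquad b(\varrho)=\frac\pi{3au}\sin\frac{\pi a\varrho}u.\tag{C.1}
$$
For $\varrho>10$ and $0\le\alpha\le1$ we have $E^\alpha>10N$, so such densities do not compete for the ground state.

Minimize $E^\alpha-\mu N$ over $N\in4\mathbb Z$. Strict convexity of $e$ shows that the minimum has parameters given by
$$
e'(\rho)=\mu,\qquad A=e''(\rho)/2,\qquad B=b(\rho).
$$
One computes $3B/A=u^2$. The free model is the case $\alpha=0$, which gives (b) once (a) is proved.

*Proof of (a).* As $\beta\to\infty$, both $b$ and $\gamma$ in Section 2.1.1 tend to zero. First order perturbation theory restricts $\mathcal T$ to the rows with no spin opposite to both neighbours. On these rows, domain walls hop while staying at distance at least two.

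A row with $N$ kinks has $(m-N)/2$ walls. Delete one bond next to each wall, as in [VB, Go]. This gives hard-core particles with $N$ holes, on a ring of $(m+N)/2$ bonds. The Perron–Frobenius eigenvector depends only on the gaps between particles, so the two systems have the same ground state energy.

That energy is $E^{1/2}(\ell,N)-\mu N$. With $q_*=\frac12-\frac14a\rho_*$, the equation $e'(\rho_*)=\mu$ is (1.2), and $u=2(1-q_*)$.

*Proof of (c).* We use the Bethe ansatz for the $q$-boson chain [BIK, vD]. For $-1<q<1$ put $\alpha=(1+q)/(1-q)$, and let $\vartheta(p)=2\arctan(\alpha\tan(p/2))$, continued smoothly. The equations
$$
\ell p_i+\sum_{j=1}^N\vartheta\big(a(p_i-p_j)\big)=2\pi I_i\tag{C.2}
$$
have a unique real solution, continuous in $q$. The associated Hall–Littlewood function is a nonzero eigenvector, with energy $J\sum_i\varepsilon_a(p_i)-\tilde\mu N$.

At $q=0$ this is the Perron–Frobenius vector, and $\sum_i\varepsilon_a(p_i)=E^1$. The lowest eigenvalue is simple for every $q$, so by continuity the vector remains the ground state. For $q\le0$ the hopping amplitudes are at most those for $q=0$. Hence the energy is at least $JE^1-\tilde\mu N$, and we may again assume $\varrho\le10$.

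Look for a solution $p_i=\varrho\,\phi(I_i/N)$, with $\phi$ analytic and bounded on the unit disc. Equation (C.2) follows from
$$
\phi(w)+\int\vartheta\big(a\varrho(\phi(w)-\phi(w'))\big)\,\sigma_N(dw')=2\pi w,
$$
where $\sigma_N$ is the uniform measure on the points $I_i/N$. For small $a$ this is a contraction problem. Its solution is analytic in $\varrho$, in $\alpha$, and in $\sigma_N$ regarded as a functional on bounded analytic functions.

The midpoint rule gives $\sigma_N=\sigma_\infty+N^{-2}\sigma'+O(N^{-4})$. So the energy has an expansion of the form (C.1). Replacing $\vartheta(p)$ by $\alpha p$ gives exactly the hard rod energy, and changes the equation by $O(a^3)$. Thus the functions $e$ and $b$, and their $\varrho$-derivatives, differ from (C.1) by $O(a^3)$.

Given $P$, choose $\tilde\mu=Je'(\rho)$. The ratio
$$3B/A=(1+\alpha a\rho)^2+O(a^3)$$
is continuous in $\alpha$. By the intermediate value theorem it takes the prescribed value at some $\alpha=\frac12+O(a^2)$, that is, at some $q$ close to $-1/3$. The value of $B$ then fixes $J=1+O(a^3)$. ∎

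## References

[BGPS] G. Benfatto, G. Gallavotti, A. Procacci, B. Scoppola, Beta function and Schwinger functions for a many fermions system in one dimension, Commun. Math. Phys. 160 (1994) 93.

[BIK] N. M. Bogoliubov, A. G. Izergin, N. A. Kitanine, Correlation functions for a strongly correlated boson system, Nucl. Phys. B 516 (1998) 501.

[BM] F. Bonetto, V. Mastropietro, Quantum phase transition in an interacting fermionic chain, Ann. Henri Poincaré 17 (2016) 459.

[BS] A. Böttcher, B. Silbermann, *Analysis of Toeplitz Operators*, Springer, 2006.

[BY] D. Brydges, H.-T. Yau, Grad φ perturbations of massless Gaussian fields, Commun. Math. Phys. 129 (1990) 351.

[CD] A. K. Chandra, S. Dasgupta, Floating phase in 2D ANNNI model, arXiv:0705.0601.

[CFHLB] S. N. Coppersmith, D. S. Fisher, B. I. Halperin, P. A. Lee, W. F. Brinkman, Dislocations and the commensurate-incommensurate transition in two dimensions, Phys. Rev. Lett. 46 (1981) 549.

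[DS] E. I. Dinaburg, Ya. G. Sinai, An analysis of ANNNI model by Peierls contour method, Commun. Math. Phys. 98 (1985) 119.

[Ell] R. J. Elliott, Phenomenological discussion of magnetic ordering in the heavy rare-earth metals, Phys. Rev. 124 (1961) 346.

[FSe] M. E. Fisher, W. Selke, Infinitely many commensurate phases in a simple Ising model, Phys. Rev. Lett. 44 (1980) 1502.

[FSp] J. Fröhlich, T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, Commun. Math. Phys. 81 (1981) 527.

[GMRT] A. Giuliani, V. Mastropietro, B. Renzi, F. Toninelli, Rough-to-frozen transition in non-integrable dimer models, arXiv:2611.05516.

[GMT] A. Giuliani, V. Mastropietro, F. Toninelli, Non-integrable dimers: universal fluctuations of tilted height profiles, Commun. Math. Phys. 377 (2020) 1883.

[Go] G. Gómez-Santos, Generalized hard-core fermions in one dimension: an exactly solvable Luttinger liquid, Phys. Rev. Lett. 70 (1993) 3780.

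[HC] Y. Hu, P. Charbonneau, Resolving the two-dimensional ANNNI model using transfer matrices, arXiv:2012.09747.

[KM] S. Keiser, J. Machta, High resolution study of the 2D ANNNI model using a two-replica cluster algorithm and population annealing, arXiv:2606.00882.

[KP] R. Kotecký, D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103 (1986) 491.

[KR] T. Kennedy, S. Rychkov, Tensor RG approach to high-temperature fixed point, J. Stat. Phys. 187 (2022) 33.

[LL] B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.

[Ni] T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom. 12 (1977) 629.

[SMS] T. Shirakura, F. Matsubara, N. Suzuki, Kosterlitz–Thouless phase transition of the ANNNI model in two dimensions, arXiv:1406.6464.

[SN] T. Shirahata, T. Nakamura, Infinitesimal incommensurate stripe phase in an axial next-nearest-neighbor Ising model in two dimensions, arXiv:cond-mat/0108414.

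[VB] J. Villain, P. Bak, Two-dimensional Ising model with competing interactions: floating phase, walls and dislocations, J. Physique 42 (1981) 657.

[vD] J. F. van Diejen, Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle, Commun. Math. Phys. 267 (2006) 451.

[We] F. J. Wegner, Some invariance properties of the renormalization group, J. Phys. C 7 (1974) 2098.
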